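\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\newcommand{\enumcut}{\textsc{Enum-Hypergraph-$k$-Cut}}
\newcommand{\mypara}[1]{\medskip\noindent{\bf #1}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\eps}{\varepsilon}

\title{Deterministic enumeration of all minimum $k$-cut-sets in hypergraphs with $n^{k+o(1)}$ maximum flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of listing all minimum $k$-cut-sets of a hypergraph with $n$ vertices and size $p$, for fixed $k\ge3$. Beideman, Chandrasekaran, and Wang gave the first deterministic polynomial-time algorithm and later reduced its run-time to $O(n^{16k-25}p)$. We give a deterministic algorithm that uses $n^{k+o(1)}$ maximum flow computations. The exponent matches the worst-case number of solutions. The analysis rests on a new structural result: in a hypergraph of arbitrary rank, only $n^{k-1+o(1)}$ vertex partitions are strictly cheaper than a minimum $k$-cut-set. The exponent $k-1$ is optimal.
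\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a hypergraph with positive hyperedge costs $c$, and let $n:=|V|$ and $p:=\sum_{e\in E}|e|$. A set $F\subseteq E$ is a \emph{$k$-cut-set} if $G-F$ has at least $k$ connected components. We write $\lambda$ for the least cost of a $k$-cut-set. The problem \enumcut{} asks for all $k$-cut-sets of cost $\lambda$. Throughout, $k$ is a constant. Hyperedges of cost zero can be added to any solution, so we assume that they have been deleted.

\mypara{Partitioning formulation.}
The cost of a partition of $V$ is the total cost of the hyperedges that meet at least two of its parts. Thus $\lambda$ is also the least cost of a partition into $k$ non-empty parts. There may be exponentially many optimum partitions, as when $V$ is the only hyperedge. This is why one lists cut-sets. A cycle has $\binom nk$ minimum $k$-cut-sets, and every hypergraph has $O(n^{2k-2})$ \cite{CXY}.

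\medskip
Beideman, Chandrasekaran, and Wang \cite{BCW1} solved \enumcut{} deterministically in time $n^{O(k^2)}p$. The fastest deterministic algorithm known to us is their later one, which takes time $O(n^{16k-25}p)$ \cite{BCW2}. Our main result lowers the exponent to that of the cycle example.

\begin{theorem}\label{thm:main}
For every fixed $k\ge3$, \enumcut{} has a deterministic algorithm that performs $n^{k+o(1)}$ maximum flow computations in networks with $O(p)$ arcs and uses $n^{k+o(1)}p$ additional time.
\end{theorem}

Maximum flow with polynomially bounded integer capacities takes deterministic almost-linear time \cite{vdB}. For such costs the total run-time is therefore $n^{k+o(1)}p^{1+o(1)}$. We do not claim that this is optimal. A cycle with parallel edges has explicit output size $\Omega(n^{k-1}p)$, and we fall short of that bound by a factor of about $n$.

\subsection{Technical overview and main structural results}

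The algorithm builds the components of $G-F$ one at a time and explores partial solutions in order of cost. To count partial solutions we use the following notion. A \emph{labeling} is a map $P:V\to[k]$ such that each of the classes $P^{-1}(1),\dots,P^{-1}(k-1)$ is empty or induces a connected subhypergraph. We write $\delta(P)$ for the set of hyperedges that receive at least two labels. The cost of $P$ is $c(\delta(P))$. Partial solutions fall into two cases.

\mypara{Case 1.} The cost is exactly $\lambda$. We handle such a partial solution with one flow computation, so the following bound suffices.

\begin{theorem}\label{thm:weak}
For fixed $k\ge3$ and $\gamma>k$, every $n$-vertex hypergraph has $O(n^\gamma)$ labelings of cost at most $\lambda$.
\end{theorem}

\mypara{Case 2.} The cost is less than $\lambda$. We try every way of adding one vertex, which takes $O(n)$ flow computations. The next theorem pays for this and is our main technical contribution.

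\begin{theorem}\label{thm:strict}
For fixed $k\ge3$ and $\gamma>k-1$, every $n$-vertex hypergraph has $O(n^\gamma)$ labelings of cost less than $\lambda$.
\end{theorem}

A partition of cost less than $\lambda$ leaves at most $k-1$ components, and these form a labeling. Hence there are at most $n^{k-1+o(1)}$ such partitions. The $\binom n{k-1}$ partitions of a cycle into $k-1$ arcs show that the exponent is tight. Similarly, Theorem \ref{thm:weak} bounds the number of minimum $k$-cut-sets by $n^{k+o(1)}$.

Theorem \ref{thm:strict} assumes no gap between the costs and $\lambda$, so approximate arguments alone cannot prove it. Moreover, large hyperedges may carry almost all of the cost. We take an extremal counterexample and first discard the hyperedges that are almost always cut. We then show that many labelings have at least $k$ disjoint local \emph{features}. A feature is either a small part that is cut off, or a cut through a small region that admits many similar cuts. Approximate comparisons rule out every configuration except $k$ features of the second kind with nearly equal weights, as in a cycle. An exact exchange argument rules out this last configuration.

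\mypara{Organization.}
Section \ref{sec:algo} derives Theorem \ref{thm:main} from the two counting theorems. Section \ref{sec:features} finds the features. Sections \ref{sec:weak} and \ref{sec:strict} prove Theorems \ref{thm:weak} and \ref{thm:strict}. Section \ref{sec:open} lists open problems.

\subsection{Related work}

\mypara{Graphs.}
Goldschmidt and Hochbaum \cite{GH} gave the first polynomial-time algorithm for fixed $k$. Gupta, Harris, Lee, and Li \cite{GHLL} proved that there are $O(n^k)$ minimum $k$-cuts. Vaughn \cite{Vau} finds one deterministically in time $\widetilde O(n^{k-1})$, after merging parallel edges.

Henzinger and Williamson \cite{HW} showed that $O(n^2)$ cuts have value strictly below $3/2$ times the minimum. The closest result to Theorem \ref{thm:strict} is due to Cong and Xu \cite{CoXu}: a graph has $O(n^{\lceil\alpha k\rceil-1})$ $k$-cuts of cost strictly below $\alpha\lambda$. Theorem \ref{thm:strict} shows the same drop in the exponent at a strict threshold, for hypergraphs of any rank.

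\mypara{Hypergraphs.}
For $k=2$, a total of $\binom n2$ terminal cut computations suffices \cite{BCW1}. For general $k$, randomized algorithms were given in \cite{CXY,FPZ}; the faster one takes time $\widetilde O(|E|n^{2k-2})$. Chandrasekaran and Chekuri \cite{CC} found one minimum $k$-cut-set deterministically.

\mypara{Ideas that we borrow.}
The containment argument in Claim \ref{clm:reach} comes from \cite{GH,CC,BCW1}. Using earlier vertices as sinks follows \cite{HO}, and exploring cuts in order of cost follows \cite{VY}. The comparison with $k-1$ random singletons in Lemma \ref{lem:weights} comes from \cite{CXY}. The monotone subsequence in Lemma \ref{lem:links} is a weak form of a theorem of Atminas \cite{Atm}. Lemma \ref{lem:features} uses a decomposition in the spirit of unbreakable decompositions \cite{CLPPS}, and a packing by size in the spirit of Lomonosov's bound for cross-free families (see \cite{KPT}). We prove the forms that we need.

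\subsection{Preliminaries}

We ignore hyperedges with fewer than two vertices, and set $\lambda=\infty$ if $n<k$. The hypergraph $G[Z]$ consists of the hyperedges contained in $Z$. We write $\delta_Z(X)$ for the hyperedges of $G[Z]$ that meet both $X$ and $Z\setminus X$, and $\delta(X):=\delta_V(X)$. For any non-negative weights, the cut function is symmetric and submodular.

An \emph{$(S,T)$-terminal cut} is a set that contains $S$ and avoids $T$. Lawler's network \cite{Law} has two nodes $e',e''$ for each hyperedge $e$. It has an arc $e'\to e''$ of capacity $c(e)$, and infinite arcs $v\to e'$ and $e''\to v$ for $v\in e$. Fix a maximum flow from $S$ to $T$. Minimum $(S,T)$-terminal cuts correspond bijectively to the node sets that contain $S$, avoid $T$, and have no outgoing residual arc \cite{PQ}. The bijection preserves inclusion, and the node set contains $e''$ exactly when the cut contains $e$. In particular, there is a unique inclusion-wise minimal minimum cut.

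\section{Enumeration Algorithm}\label{sec:algo}

We may assume that $0<\lambda<\infty$, so $n=O(p)$. Fix an order on $V$. A \emph{state} is a sequence $(U_1,\dots,U_j)$ of disjoint non-empty vertex sets. We associate with it the set $Z:=V\setminus(U_1\cup\dots\cup U_{j-1})$ and the set $T$ of vertices of $Z$ that precede every vertex of $U_j$. We require $T\ne\emptyset$. The cut-set of the state is $\bigcup_i\delta(U_i)$, and the cost of the state is the cost of this cut-set. Let $\cl(S)$ be the minimal minimum $(S,T)$-terminal cut in $G[Z]$. There are three moves.
\begin{itemize}
\item \emph{Open.} Pick a vertex $s$ of $Z':=V\setminus\bigcup_iU_i$ other than the first. Append the minimal minimum cut of $G[Z']$ that separates $s$ from the earlier vertices of $Z'$. This move also applies to the empty sequence.
\item \emph{Grow.} Pick $v\in Z\setminus(T\cup U_j)$ and replace $U_j$ by $\cl(U_j\cup\{v\})$.
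\item \emph{Slide.} Consider the minimum $(U_j,T)$-terminal cuts of $G[Z]$ that contain a hyperedge of $\delta_Z(U_j)$. Replace $U_j$ by an inclusion-wise minimal one.
\end{itemize}
Every generated state satisfies $U_j=\cl(U_j)$. Hence no move decreases the cost, and a slide preserves it. The algorithm appears in Figure \ref{fig:algo}.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.92\textwidth}
\textbf{Algorithm Enum-Cuts$(G,k)$}
\begin{enumerate}
\item Generate all states obtained by opening the empty sequence.
\item Give each newly generated state two tasks. Its \emph{slide task} performs all slides, and its \emph{expansion task} performs all open and grow moves. Order pending tasks by the cost of their state, with slide tasks first among ties.
\item Maintain $\hat\lambda$, the least cost of a generated state whose cut-set is a $k$-cut-set (initially $\infty$).
\item While the first pending task is a slide task of cost at most $\hat\lambda$ or an expansion task of cost less than $\hat\lambda$, perform it.
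\item Return the distinct $k$-cut-sets of cost $\hat\lambda$ among the cut-sets of generated states.
\end{enumerate}
\end{minipage}}
\caption{Algorithm to enumerate minimum $k$-cut-sets.}\label{fig:algo}
\end{figure}

Call a task \emph{useful} if it is a slide task of cost at most $\lambda$ or an expansion task of cost less than $\lambda$.

\begin{claim}\label{clm:reach}
Every minimum $k$-cut-set $F$ is the cut-set of a state that is generated by Step 1 followed by useful tasks.
\end{claim}
\begin{proof}
Let $C_1,\dots,C_q$ be the components of $G-F$, in decreasing order of their first vertices. We follow states $(C_1,\dots,C_{j-1},U)$ with $j<q$, where $U\subseteq C_j$ contains the first vertex of $C_j$. The set $T$ then avoids $C_j$ and meets each of $C_{j+1},\dots,C_q$. Write $f(X):=c(\delta_Z(X))$.

Let $\emptyset\ne S\subseteq C_j$ and $X:=\cl(S)$. Moving $X$ into $C_j$ leaves $q\ge k$ non-empty parts. The resulting partition costs at most $\lambda-f(C_j)+f(C_j\cup X)$, so $f(C_j\cup X)\ge f(C_j)$. Submodularity gives $f(C_j\cap X)\le f(X)$, and minimality gives $X\subseteq C_j$. Also $f(X)\le f(C_j)$, so the states that we follow cost at most $\lambda$.

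Start by opening at the first vertex of $C_1$. There are four cases.
\begin{itemize}
\item If the cost is below $\lambda$ and $U\ne C_j$, grow by a vertex of $C_j\setminus U$.
\item If the cost is below $\lambda$ and $U=C_j$, then $j+1<q$. Open at the first vertex of $C_{j+1}$.
\item If the cost is $\lambda$ and $U\ne C_j$, then $C_j$ is a minimum $(U,T)$-terminal cut. It is connected, so it contains a hyperedge of $\delta_Z(U)$. Hence some slide stays inside $C_j$.
\item If the cost is $\lambda$ and $U=C_j$, the cut-set is a subset of $F$ of the same cost, so it equals $F$.
\end{itemize}
Each of the first three cases enlarges the state, so we reach the fourth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Useful tasks precede all other tasks, and they pass the test in Step 4 because $\hat\lambda\ge\lambda$. When no useful task is pending, Claim \ref{clm:reach} shows that every minimum $k$-cut-set has been found. Then $\hat\lambda=\lambda$ and the algorithm stops. So it is correct and performs only useful tasks.

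Let the \emph{size} of a state be the total number of components of $G[U_1],\dots,G[U_j]$. Every component of $G[\cl(S)]$ meets $S$, since dropping a component does not increase the cost. Hence open and grow moves increase the size by at most one. A slide yields $\cl(U_j\cup e)$ for some $e\in\delta_Z(U_j)$, so it does not increase the size. A state of cost less than $\lambda$ has size at most $k-2$, because $T\neq\emptyset$. Thus every generated state has size at most $k-1$.

Give each component of such a state its own label, and give the remaining vertices label $k$. This is a labeling of the same cost, and each labeling arises from $O(1)$ states. By Theorems \ref{thm:weak} and \ref{thm:strict}, we perform at most $n^{k+o(1)}$ slide tasks and $n^{k-1+o(1)}$ expansion tasks.

An expansion task takes at most $2n$ flow computations. A slide task takes one, from $U_j$ to $T$ in $G[Z]$. In its residual network, mark the nodes $e''$ with $e\in\delta_Z(U_j)$ that cannot reach $T$. The slides correspond to the strongly connected components that contain a marked node and reach no marked node outside themselves. We find these in time $O(p)$, and each slide in a further $O(p)$ time.

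If a state has $t$ slides, their unions give $2^t$ distinct states of the same cost and no larger size. Theorem \ref{thm:weak} then gives $t=O(\log n)$. So $n^{k+o(1)}$ states are generated in total. Evaluating a state, detecting duplicates, and updating the queue take time $O(p\log n)$.
\end{proof}

\section{Features of labelings in an extremal hypergraph}\label{sec:features}

We start both counting proofs together. For Theorem \ref{thm:weak}, let $h:=k+1$ and call a labeling \emph{cheap} if it costs at most $\lambda$. For Theorem \ref{thm:strict}, let $h:=k$ and call it cheap if it costs less than $\lambda$.

Fix $\gamma>h-1$ and suppose that the number of cheap labelings is not $O(n^\gamma)$. Then, for arbitrarily large $n$, some $n$-vertex hypergraph $G$ has $N\ge n^\gamma$ cheap labelings, and no hypergraph with fewer vertices has a larger ratio $N/n^\gamma$. Contracting the parts of a partition $\Pi$ preserves connectivity and does not decrease $\lambda$. Therefore
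\begin{equation}\label{eq:ext}
\text{at most $(|\Pi|/n)^\gamma N$ cheap labelings are constant on every part of $\Pi$.}
\end{equation}

We choose constants in the following order: first $r,\rho,M$, then a small $\eps$, then $C,J,K$, and then a large $b$. Finally, $n$ is large in terms of all of them. The notation $O(\eps)$ hides constants that depend only on $k$ and $\gamma$.

\subsection{Discarding hyperedges that are almost always cut}

\begin{lemma}\label{lem:weights}
There are $r$ and $\rho>0$, depending only on $k$ and $\gamma$, such that for every $\eps>0$ there is $C\geq1$ with the following property. For large $n$, there exist weights $w:E\to\mathbb R_{\ge0}$, a number $\lambda^*$, and at least $\rho N$ cheap labelings, called \emph{good}, such that:
\begin{enumerate}[(a)]
\item the hyperedges crossing any $k$-partition have weight at least $\lambda^*$;
\item every good $P$ satisfies $w(\delta(P))\le\min\{\lambda^*+\eps,\,C-1\}$;
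\item for every good $P$, the hyperedges of $\delta(P)$ of size at most $r$ have weight at least $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $\kappa\in(0,1)$ with $(k-1)(1+\kappa)^2<\gamma$, and let $r:=\lceil k/\kappa\rceil$. Call a hyperedge \emph{short} if its size is at most $r$, and \emph{long} otherwise.

Let $P$ be uniform among the cheap labelings in which every class misses at least $k-1$ vertices. This excludes $O(n^{k-2})=o(N/n)$ labelings. Let $z_e:=\Pr[e\notin\delta(P)]$ and $u_e:=1-(|e|-1)/n$. Contracting $e$ in \eqref{eq:ext} gives $z_e\le(1+o(1/n))u_e^\gamma$. Since $u_e\le1-1/n$,
\[
z_e\le u_e^{(k-1)(1+\kappa)^2}\le1-1/n .
\]
Moreover, $z_e=0$ if $u_e<k/n$.

Let $y_e$ be the probability that $k-1$ random distinct vertices avoid $e$. If $u_e\ge k/n$, then $y_e\ge(u_e-(k-1)/n)^{k-1}$. The concave function $u-u^{1+\kappa}$ is at least $(k-1)/n$ at both ends of the interval $[k/n,\,1-r/n]$, and hence throughout it. It follows that
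\begin{equation}\label{eq:long}
z_e\le y_e^{1+\kappa}\qquad\text{for every long $e$.}
\end{equation}
Isolating $k-1$ vertices costs at least $\lambda$, while $P$ costs at most $\lambda$. Hence $\sum_ec(e)(y_e-z_e)\le0$.

If there were no short hyperedges, this and \eqref{eq:long} would force $z_e=0$ for all $e$. The connected classes of $P$ would be singletons, giving $N=O(n^{k-1})$, which is false. So we may scale the costs to make the short hyperedges cost $2n$ in total. Short hyperedges have $y_e\ge1-kr/n$, so
\begin{equation}\label{eq:basic}
\sum_{e\text{ short}}c(e)(1-z_e)+\sum_{e\text{ long}}c(e)(y_e-z_e)\le2kr .
\end{equation}
All terms on the left are non-negative.

\mypara{Short hyperedges.}
Let $\sigma(P)\le2n$ be the cost of the short hyperedges in $\delta(P)$. We have $\mathbb E[\sigma]\ge2$, and we now bound the tail of $\sigma$.

A long $e$ with $|e|\le n/2$ satisfies $y_e-z_e\ge y_e(1-y_e^\kappa)\ge3^{-k}\kappa|e|/n$. By \eqref{eq:basic}, $\sum_{|e|\le n/2}c(e)|e|=O(n)$. Fix an integer $1\le t\le2n$. Call a vertex \emph{light} if the hyperedges of size at most $n/2$ that contain it cost less than $t/k$. All but $O(n/t)$ vertices are light.

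Suppose that $\sigma(P)\ge t$ and that $k-1$ light vertices lie outside a largest class of $P$. Every hyperedge of size above $n/2$ that contains one of them is long and belongs to $\delta(P)$. Isolating these vertices then costs less than $t+c(\delta(P))-\sigma(P)\le\lambda$, which is impossible.

Now divide the light vertices into $t$ groups of size $O(n/t)$. If $\sigma(P)\ge t$, then $P$ is constant on the light vertices outside some $k-2$ groups. By \eqref{eq:ext}, $\Pr[\sigma\ge t]=O(t^{k-2-\gamma})$. As $\gamma-k+2>1$, there is a constant $t_0$ such that values $\sigma\ge t_0$ contribute at most $1/2$ to $\mathbb E[\sigma]$. Thus $\Pr[\sigma\ge1]\ge1/(2t_0)$.

\mypara{Long hyperedges.}
Let $\kappa':=\kappa/(1+\kappa)$. For a small $\zeta>0$, let $E^*$ be the set of long hyperedges with $z_e\le\zeta$. By \eqref{eq:long}, we have $y_e-z_e\ge(\zeta^{-\kappa'}-1)z_e$ on $E^*$, and $y_e-z_e\ge\zeta\kappa'(1-z_e)$ for the other long hyperedges. So \eqref{eq:basic} gives
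\[
\mathbb E[c(E^*\setminus\delta(P))]\le\frac{2kr}{\zeta^{-\kappa'}-1}
\qquad\text{and}\qquad
\mathbb E[c(\delta(P)\setminus E^*)]\le\frac{2kr}{\zeta\kappa'} .
\]
Choose $\zeta$ small and then $C$ large. By Markov's inequality, with probability at least $1/(4t_0)$ we have $\sigma(P)\ge1$, $c(E^*\setminus\delta(P))\le\eps$, and $c(\delta(P)\setminus E^*)\le C-1$. Call these labelings good. Set $w:=0$ on $E^*$ and $w:=c$ elsewhere, and take $\lambda^*:=\lambda-c(E^*)$ and $\rho:=1/(5t_0)$.
\end{proof}

From now on, write $d(X):=w(\delta(X))$ and $d_Z(X):=w(\delta_Z(X))$. Let $M:=2kr$. We will often use (a) in the following form: if $Y_1,\dots,Y_{k-1}$ are disjoint, non-empty, and do not cover $V$, then $w(\bigcup_i\delta(Y_i))\ge\lambda^*$.

\subsection{Pieces}

\begin{lemma}\label{lem:many}
If $P$ is good and $Y_1,\dots,Y_M$ are disjoint and non-empty, then $w(\bigcup_i\delta(Y_i)\setminus\delta(P))\ge1/3$.
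\end{lemma}
\begin{proof}
A random choice of $k-1$ of the sets meets a given short hyperedge with probability at most $1/2$. By (c), some choice avoids hyperedges of $\delta(P)$ of weight at least $1/2$. By (a) and (b), the weight in the statement is at least $1/2-\eps$.
\end{proof}

Start from the classes of a good labeling $P$. While some part $X$ has a non-empty proper subset $Y$ with $d_X(Y)<\eps$, split $X$ along $Y$. By Lemma \ref{lem:many}, this stops with fewer than $M$ parts. We fix one outcome and call its parts the \emph{pieces} of $P$.

Let $F(P)\supseteq\delta(P)$ be the set of hyperedges that meet at least two pieces. Then
\[
w(F(P)\setminus\delta(P))\le M\eps,\qquad w(F(P))\le\lambda^*+O(\eps),\qquad w(F(P))\le C .
\]
In particular, every piece $X$ has $d(X)\le C$. A \emph{piece} with no labeling named means a piece of some good labeling.

\begin{lemma}\label{lem:determine}
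If $P$ is good, then at most $k^M$ labelings $Q$ satisfy $w(\delta(Q)\setminus F(P))<1/(4M)$.
\end{lemma}
\begin{proof}
Continue splitting the pieces of $P$, now with threshold $1/(4M)$. Since $M\eps+1/4<1/3$, Lemma \ref{lem:many} again gives fewer than $M$ parts. Every such $Q$ is constant on each part.
\end{proof}

\begin{lemma}\label{lem:cross}
There is a constant $J$ with the following property. Let $W\subseteq V$, and let $\mathcal X$ be a family of pieces, none contained in $W$. Then some subfamily of at most $J\,d(W)$ pieces covers $W\cap\bigcup\mathcal X$.
\end{lemma}
\begin{proof}
Pass to a minimal covering subfamily, so that each member has a vertex in $W$ that lies in no other member. For $i\ge2$, let $S_i$ be the set of vertices of $W$ that lie in at least $i$ members.

For $X\in\mathcal X$, the set $Y:=(X\cap W)\setminus S_i$ is a non-empty proper subset of $X$. Hence $d_X(Y)\ge\eps$. Each hyperedge of $\delta_X(Y)$ belongs to $\delta(W)\cup\delta_W(S_i)$. It is also contained in fewer than $i$ members, because it meets $Y$. Therefore
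\[
\eps|\mathcal X|/i\le d(W)+d_W(S_i).
\]
A hyperedge that lies in $t$ of the sets $\delta_W(S_i)$ lies in $\delta(X)$ for at least $t$ members $X$. So $\sum_id_W(S_i)\le C|\mathcal X|$. Choose $J$ with $\eps\sum_{i=2}^J1/i\ge C+1$, and sum the displayed inequality over $i=2,\dots,J$.
\end{proof}

\subsection{Links}

Let $R\subseteq V$. A \emph{trace} on $R$ is a set $A=X\cap R$, where $X$ is a piece of a good labeling that has no piece contained in $R$. The trace $A$ is a \emph{link} if there are disjoint non-empty sets $Y_1,\dots,Y_M\subseteq R\setminus A$ such that, for every $\ell\le M$,
\begin{equation}\label{eq:link}
w\Big(\Big\{e\in\bigcup_{i\le\ell}\delta(Y_i):e\cap A=\emptyset\Big\}\Big)\le\ell\,d_R(A)+\eps .
\end{equation}
For example, if $R$ is a long path, then $A$ could be a prefix and the $Y_i$ the next vertices.

Let $P$ be the labeling that gives a link $A$. The hyperedges of $\delta(Y_i)$ that meet $A$ lie in $F(P)$. So Lemma \ref{lem:many} gives $Md_R(A)+\eps+M\eps\ge1/3$, and hence
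\begin{equation}\label{eq:glow}
d_R(A)\ge1/(4M)\qquad\text{for every link $A$ on $R$.}
\end{equation}

\begin{lemma}\label{lem:links}
There is a constant $K$ such that, whenever $d(R)\le8C$, at most $K$ traces on $R$ are not links.
\end{lemma}
\begin{proof}
We show that every sufficiently long sequence of distinct traces contains a link. The required length will not depend on $R$. The values $d_R(A)$ lie in $[0,C]$, so we may assume that they differ by at most $\eps/(2M)$.

\mypara{A monotone subsequence.}
Let $m:=\lfloor8JC\rfloor+1$. By Lemma \ref{lem:cross}, there are no $m$ traces each having a vertex that the others lack. Nor are there $m$ traces $A_t$ and vertices $v_t\in R$ such that $v_t$ lies in all of them except $A_t$. Indeed, take the piece containing $v_t$ in the labeling that gives $A_t$. These pieces would form a configuration of the first kind.

Color each increasing $(2m+1)$-tuple of traces by the set of $0/1$ membership strings that the vertices of $R$ have on it. By Ramsey's theorem, pass to a long monochromatic subsequence. The strings $0^m10^m$ and $1^m01^m$ do not occur on it. Otherwise, the tuples centered at $m$ consecutive positions would give one of the two excluded configurations.

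Keep only every $(2m)$-th trace, leaving at least $2m-1$ traces unkept at each end. Suppose that a vertex has membership values $x,\bar x,x$ on three kept traces. These traces divide the sequence into four stretches. On stretch $i$, the vertex takes some value $x_i$ at least $m$ times.

If $x_1=x_4$, then one of the three traces yields a forbidden string. Otherwise, by symmetry, $x_1=\bar x$ and $x_4=x$. If $x_2=\bar x$, the first trace yields a forbidden string with stretches 1 and 2. If $x_2=x$, the second trace yields one with stretches 2 and 4. So the membership of every vertex is monotone along the kept traces.

\mypara{Finding the link.}
After possibly reversing the sequence and passing to a subsequence, we have traces $A_0,\dots,A_q$ with $Y_t:=A_t\setminus A_{t-1}\ne\emptyset$ for all $t$. Let $Z:=A_q\setminus A_0$. Then $A_t\cap Z=Y_1\cup\dots\cup Y_t$, and $d(Z)\le d(R)+2C\le10C$.

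We test $A_t$ with the sets $Y_{t+1},\dots,Y_{t+M}$. Let $e$ be counted on the left of \eqref{eq:link}, and let $Y_f$ be the first layer that $e$ meets. Then $t<f\le t+\ell$.

If $e\subseteq Z$, then $e\in\delta_R(A_f)$. These hyperedges have total weight at most $\ell\,d_R(A_t)+\eps/2$. Otherwise $e\in\delta(Z)$, and $e$ is counted for at most $M$ values of $t$. For some $t\le q-M$, the hyperedges of this second kind therefore weigh at most $10CM/(q-M)\le\eps/2$. This $A_t$ is a link.
\end{proof}

\subsection{Regions and features}

Call a set $S$ \emph{admissible} if $|S|\le2b^2$ and $d(S)\le8C$. Choose a family of disjoint admissible sets, called \emph{regions}, to maximize
\[
(\text{number of covered vertices})-b\cdot(\text{number of regions}).
\]
Every region has at least $b$ vertices. Moreover,
\begin{equation}\label{eq:uncov}
\text{every admissible set has at most $b$ uncovered vertices.}
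\end{equation}
To see this, let $S$ be admissible and consider the regions $R$ in turn. We have $d(R\setminus S)+d(S\setminus R)\le d(R)+d(S)$. So we can replace $R$ by $R\setminus S$, or $S$ by $S\setminus R$, and keep both admissible. At the end we may add $S$ to the family, which would improve it if \eqref{eq:uncov} failed.

A piece is \emph{tiny} if it has at most $2b^2$ vertices. Tiny pieces are admissible. Apply Lemma \ref{lem:cross} to the complement of a tiny piece $X$. It shows that the tiny pieces meeting $X$ have a union of bounded size. So each tiny piece meets $O(1)$ others. By considering a maximal disjoint family, we see that there are $O(n)$ tiny pieces. These two bounds depend on $b$.

Let $P$ be good. A region is \emph{active} for $P$ if it contains no piece of $P$ and the trace of some piece of $P$ on it is a link. We fix one such link for each active region. A tiny piece of $P$ is \emph{free} if it meets no active region. The \emph{features} of $P$ are its active regions and its free pieces. They are pairwise disjoint.

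\begin{lemma}\label{lem:features}
If $b$ is large enough, then at least $\rho N/2$ good labelings have at least $h$ features.
\end{lemma}
\begin{proof}
In this proof, implicit constants do not depend on $b$. We build a partition $\Pi_0$ with few parts such that a labeling can vary inside a part only near its features.

\mypara{Cells.}
Call $Y$ \emph{small} if $|Y|<b^2$ and $d(Y)<4C$. Start with the single cell $V$. While there are a cell $Z$ and a piece $X$ such that neither $Z\cap X$ nor $Z\setminus X$ is small, split $Z$ into these two sets.

A split increases $\sum_Zd(Z)$ by at most $2C$, and every cell has $|Z|/b^2+d(Z)/(4C)\ge1$. After $t$ splits, therefore, $t+1\le n/b^2+t/2$. At the end there are at most $2n/b^2$ cells, and $\sum_Zd(Z)\le4Cn/b^2$.

Call an uncovered vertex of a cell $Z$ \emph{exceptional} if $Z$ is admissible, or if the vertex lies in a piece $X\not\subseteq Z$ with $X\cap Z$ small. By \eqref{eq:uncov} and Lemma \ref{lem:cross}, the cell $Z$ has at most $b+bJ\,d(Z)$ exceptional vertices. Their total number is $O(n/b)$.

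Suppose that two disjoint pieces $X,X'$ both have non-small intersections with $Z$. Then $Z\setminus X$ and $Z\setminus X'$ are small and cover $Z$, so $Z$ is admissible. We conclude that, for every good $P$ and every cell $Z$,
\begin{equation}\label{eq:cell}
\begin{gathered}
\text{the uncovered non-exceptional vertices of $Z$}\\
\text{that lie in no tiny piece of $P$ all have the same label.}
\end{gathered}
\end{equation}

Define $\Pi_0$ as follows. Each exceptional vertex is a part. The other uncovered vertices of each cell form a part. Each region is divided into the atoms generated by its non-link traces. By Lemma \ref{lem:links}, $|\Pi_0|=O(n/b)$.

\mypara{Neighborhoods.}
For a region $R$, let $\widehat R$ consist of $R$ and the uncovered vertices of all tiny pieces that meet $R$. By \eqref{eq:uncov} and Lemma \ref{lem:cross} with $W=V\setminus R$, we have $|\widehat R|\le|R|+8JCb=O(|R|)$.

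For each power of two $s\le b$, choose a maximal disjoint family of pieces with size in $[s,2s)$. For a member $X$, let $\widehat X$ be the union of all pieces with size in $[s,2s)$ that meet $X$. Lemma \ref{lem:cross} gives $|\widehat X|=O(|X|)$.

Call the sets $\widehat R$ and $\widehat X$ \emph{neighborhoods}. Their total size is $O(n\log b)$.

Given a good $P$, select one neighborhood for each feature. For an active region $R$, select $\widehat R$. For a free piece that meets some region $R$, select $\widehat R$. A free piece that meets no region has at most $b$ vertices by \eqref{eq:uncov}, and we select a neighborhood that contains it.

The selected sets contain the uncovered vertices of every tiny piece of $P$. They also contain every region $R$ that contains a piece of $P$, since that piece is free and meets only $R$. On a region $R$ with $\widehat R$ unselected, all traces of $P$ are therefore non-links. Together with \eqref{eq:cell}, this shows that $P$ is constant on each part of $\Pi_0$ once the selected sets are removed.

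\mypara{Counting.}
Divide the neighborhoods into $b$ groups, each of total size $O((n\log b)/b)$. Suppose that $P$ has at most $h-1$ features. Then $P$ is constant on the parts of a partition obtained from $\Pi_0$ by turning the vertices of some $h-1$ groups into singletons. By \eqref{eq:ext}, the number of such $P$ is at most
\[
b^{h-1}\cdot O\big((\log b)/b\big)^\gamma N .
\]
Since $\gamma>h-1$, this is below $\rho N/2$ for large $b$.
\end{proof}

\section{Proof of Theorem \ref{thm:weak}}\label{sec:weak}

We now fix $b$. Implicit constants may depend on it, except in $O(\eps)$. We still treat both values of $h$.

Suppose that good labelings $P$ and $Q$ share $k-1$ tiny pieces. The boundaries of these pieces lie in $F(P)\cap F(Q)$ and have weight at least $\lambda^*$. So $w(F(Q)\setminus F(P))=O(\eps)$. By Lemma \ref{lem:determine}, only $O(n^{k-1})=o(N)$ good labelings have $k-1$ or more tiny pieces. Hence at least $\rho N/3$ good labelings have $j\le k-2$ free pieces and $i\ge h-j$ active regions. Call these labelings \emph{typical}.

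Let $P$ be typical, with active regions $R_1,\dots,R_i$ and links $A_1,\dots,A_i$. We use the following notation:
\begin{itemize}
\item $L_x:=\delta_{R_x}(A_x)$ and $g_x:=w(L_x)$;
\item $B_x$ is the set of hyperedges of $\delta(R_x)$ that meet both $A_x$ and $R_x\setminus A_x$;
\item $\Delta$ is the union of $\delta(X)$ over the free pieces $X$ of $P$.
\end{itemize}

\begin{lemma}\label{lem:tie}
Every typical $P$ has $i+j=k$. Moreover, for all $x$ and $y$:
\begin{enumerate}[(i)]
\item $|g_x-g_y|=O(\eps)$;
\item $|(k-j)g_x+w(B_x\cup\Delta)-\lambda^*|=O(\eps)$;
\item $F(P)$ consists of $L_1\cup\dots\cup L_i\cup B_x\cup\Delta$ and further hyperedges of weight $O(\eps)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The features are disjoint, so $L_1,\dots,L_i$ and $B_x\cup\Delta$ are disjoint subsets of $F(P)$. Hence
\begin{equation}\label{eq:upper}
\sum_yg_y+w(B_x\cup\Delta)\le w(F(P))\le\lambda^*+O(\eps).
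\end{equation}
Now cut off the $j$ free pieces and the sets $Y_1,\dots,Y_{k-1-j}$ of the link $A_x$. The hyperedges of $\delta(Y_t)$ that meet $A_x$ lie in $L_x\cup B_x$. By \eqref{eq:link},
\begin{equation}\label{eq:lower}
\lambda^*\le(k-j)g_x+w(B_x\cup\Delta)+\eps .
\end{equation}
Thus $\sum_yg_y\le(k-j)\min_xg_x+O(\eps)$. We have $i\ge k-j$, and every $g_y$ is at least $1/(4M)$ by \eqref{eq:glow}. For small $\eps$ this forces $i=k-j$ and (i). Both \eqref{eq:upper} and \eqref{eq:lower} are then tight up to $O(\eps)$, which gives (ii) and (iii).
\end{proof}

When $h=k+1$, typical labelings have $i+j\ge k+1$. This contradicts Lemma \ref{lem:tie} and proves Theorem \ref{thm:weak}. \qed

\section{Proof of Theorem \ref{thm:strict}}\label{sec:strict}

Now $h=k$, and cheap labelings cost less than $\lambda$. Record the features of a typical $P$ as a $k$-tuple, with the active regions first. With each active region, also record its link and the restriction of $P$ to it.

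Each coordinate has $O(n)$ possible values. By Lemmas \ref{lem:tie}(iii) and \ref{lem:determine}, each tuple comes from $O(1)$ labelings. So there are $\Omega(n^\gamma)$ distinct tuples with a common number $j$ of free pieces. Keep one labeling for each of them.

\begin{claim}
We have $j=0$.
\end{claim}
\begin{proof}
Suppose that $1\le j\le k-2$. Since $\gamma>k-1$, some choice of the first $k-1$ coordinates has unboundedly many completions as $n$ grows. Each tiny piece meets $O(1)$ others, so we can pick $k-j$ completions by pairwise disjoint pieces.

Let $H$ be the union of $B_1$ and the boundaries of the $j-1$ common free pieces. Let $\mu$ be the maximum of $w(\delta(X)\setminus H)$ over the chosen completions $X$. Apply Lemma \ref{lem:tie}(ii) to a completion that attains $\mu$:
\[
\lambda^*\ge(k-j)g_1+w(H)+\mu-O(\eps).
\]
Cutting off the common free pieces and the sets $Y_1,\dots,Y_{k-j}$ of the link $A_1$ gives
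\[
\lambda^*\le(k-j+1)g_1+w(H)+\eps .
\]
So $\mu\le g_1+O(\eps)$. Cutting off the common free pieces and all $k-j$ completions gives
\[
\lambda^*\le w(H)+(k-j)\mu .
\]
So $(k-j)g_1\le(k-j-1)\mu+O(\eps)$. Together these give $g_1=O(\eps)$, which contradicts \eqref{eq:glow}.
\end{proof}

For each region, choose at random one of the $O(1)$ pairs consisting of a link and a restriction. Each tuple agrees with these choices with probability $\Omega(1)$. We obtain a family of $\Omega(n^\gamma)$ labelings with distinct $k$-tuples of regions, in which each region determines its link and its labels.

A \emph{line in direction $x$} is a maximal set of these labelings that share all regions except the $x$-th. A line is \emph{long} if it has more than $k^k$ members. For labelings $P$ and $Q$, let $D(P,Q)$ be the set of vertices on which they differ.

Fix a line. Let $L^0$ be the union of the sets $L_y$ of its $k-1$ common regions. For one common region $R_y$, let $B:=B_y$ and $g:=g_y$. For a member $P$, let $L_P$ be its set $L_x$. By Lemma \ref{lem:tie}, the following hold up to weight $O(\eps)$:
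\begin{equation}\label{eq:line}
\delta(P)=L^0\cup B\cup L_P,\qquad w(L_P)=g,\qquad w(B)=\lambda^*-kg .
\end{equation}
Distinct members have different $x$-th regions. So, again up to weight $O(\eps)$,
\begin{equation}\label{eq:diff}
\delta(Q)\setminus\delta(P)=L_Q\qquad\text{for distinct members $P,Q$.}
\end{equation}

\begin{claim}\label{clm:tight}
Let $P\ne Q$ lie on a long line, and let $D:=D(P,Q)$. Then $P$ and $Q$ are constant on $D$, and $d_D(Y)\ge g-O(\eps)$ for every non-empty proper subset $Y$ of $D$.
\end{claim}
\begin{proof}
Let $s:=w(\delta(Y)\cup\delta(D\setminus Y)\setminus(\delta(P)\cup\delta(Q)))$, where the set difference is applied to the whole union. We maintain a set of members, initially $\{P,Q\}$. We partition the vertices on which these members do not all agree, according to their vector of labels and their membership in $Y$. Initially there are at least two parts.

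While there are at most $k-2$ parts, at most $k^{k-2}$ labelings are constant on the parts and agree with $P$ elsewhere. So we can add a member of the line that increases the number of parts. We reach at least $k-1$ parts using at most $k-1$ members.

A hyperedge in the boundary of a part is cut by one of these members or is counted in $s$. It is not in $L^0$, because the parts avoid the common regions. By \eqref{eq:line},
\[
\lambda^*\le w(B)+(k-1)g+s+O(\eps).
\]
Hence $s\ge g-O(\eps)>0$.

If the pair $(P,Q)$ took two values on $D$, we could take $Y$ to be one of its level sets and get $s=0$. So both labelings are constant on $D$. Every hyperedge counted in $s$ then lies in $\delta_D(Y)$.
\end{proof}

\begin{claim}\label{clm:chain}
For every long line there are labels $\alpha,\beta$ and an order of the members such that each step changes some labels $\beta$ into $\alpha$ and changes nothing else.
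\end{claim}
\begin{proof}
Fix a member $P$. By Claim \ref{clm:tight}, each other member $Q$ determines an unordered pair of labels, namely the values of $P$ and $Q$ on $D(P,Q)$. We first show that $Q$ and $Q'$ determine the same pair if $D(P,Q)\ne D(P,Q')$.

Say $v\in D(P,Q)\setminus D(P,Q')$, with $P(v)=\alpha$ and $Q(v)=\beta$. Then $Q=\beta$ and $Q'=\alpha$ on $D(Q,Q')$. Take $u\in D(P,Q')$. If $Q(u)=Q'(u)$, then $u\in D(P,Q)$, so $(P(u),Q'(u))=(\alpha,\beta)$. Otherwise $Q'(u)=\alpha$ and $Q(u)=\beta$. Then $P(u)\ne\alpha$, so $u\notin D(P,Q)$ and $P(u)=\beta$.

At most $k-1$ members $Q$ share a set $D(P,Q)$, so at least two different sets occur. Hence all members determine the same pair $\{\alpha,\beta\}$. By Claim \ref{clm:tight}, their classes with label $\alpha$ are nested.
\end{proof}

In this order, a hyperedge that is uncut with label $\alpha$ stays uncut in later members. One that is uncut with label $\beta$ is uncut in earlier members, and one that is uncut with another label is always uncut. Therefore
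\begin{equation}\label{eq:interval}
\text{the members of a long line that cut a given hyperedge form an interval.}
\end{equation}

\mypara{Choosing a labeling.}
Divide each long line into $O(\log n)$ intervals, called \emph{segments}, as follows. The two end members form their own segments. Two other members lie in the same segment if, for each end member $P_0$, they have the same value of $\lfloor\log_2|D(\cdot,P_0)|\rfloor$. If $Q\ne P$ lies in the segment of $P$, and $P_0$ is the end of the line on the side of $Q$, then
\begin{equation}\label{eq:half}
D(P,Q)\subseteq D(P,P_0)\qquad\text{and}\qquad|D(P,Q)|<|D(P,P_0)|/2 .
\end{equation}

For a member $P$ of a segment with first member $P^-$ and last member $P^+$, define
\[
\tau^\pm(P):=c(\delta(P)\setminus\delta(P^\pm)),\qquad\tau(P):=\min\{\tau^-(P),\tau^+(P)\}.
\]
These quantities use the exact costs $c$.

In each segment, mark the $4k$ members with the smallest $\tau$, or all members if there are fewer. Also mark all members of lines that are not long. There are $O(n^{k-1})$ lines, so $O(n^{k-1}\log n)$ labelings are marked. Fix an unmarked labeling $P$. Let $P_x^\pm$ and $\tau_x$ refer to its segment in direction $x$, and put $Z_x:=D(P_x^-,P_x^+)$.

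\begin{claim}\label{clm:disjoint}
The sets $Z_1,\dots,Z_k$ are pairwise disjoint.
\end{claim}
\begin{proof}
Suppose not. Then $D:=D(P,Q)$ meets $D':=D(P,Q')$, where $Q$ and $Q'$ lie in the segments of $P$ in two directions $x\ne x'$. Let $\widehat D\supseteq D$ and $\widehat D'\supseteq D'$ be the larger sets in \eqref{eq:half}. The values of $g$ for the two lines differ by $O(\eps)$.

By \eqref{eq:diff}, some hyperedge inside the region $R_x$ of $P$ is cut by $P$ but not by $Q$. So $D$ meets $R_x$, whereas $D'$ avoids $R_x$. Thus $D\cap D'$ is a non-empty proper subset of $D$.

By Claim \ref{clm:tight}, the set $\delta_D(D\cap D')$ has weight at least $g-O(\eps)$. It is contained in $\delta(Q')\setminus\delta(P)$, which has weight at most $g+O(\eps)$. Hence all but $O(\eps)$ of the weight of $\delta(Q')\setminus\delta(P)$ lies inside $D$. Symmetrically, all but $O(\eps)$ of the weight of $\delta(Q)\setminus\delta(P)$ lies inside $D'$.

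Every hyperedge of $\delta(D\cup D')\setminus\delta(P)$ is cut by $Q$ or $Q'$, and it lies inside neither $D$ nor $D'$. So these hyperedges have weight $O(\eps)$. Claim \ref{clm:tight}, applied to $\widehat D$ and to $\widehat D'$, now shows that $D\cup D'$ contains both sets. But \eqref{eq:half} gives $|D|+|D'|<\max\{|\widehat D|,|\widehat D'|\}$, a contradiction.
\end{proof}

\mypara{The exact exchange.}
Choose the direction $x$ that minimizes $\tau_x(P)$, and call the minimum $\tau_0$. The segment of $P$ in this direction has $4k$ other members with $\tau\le\tau_0$. Among them, we can find $k$ members $Q_1,\dots,Q_k$, listed in order, that lie on the same side of $P$ and attain $\tau$ with the same sign. By symmetry, say $\tau^-(Q_t)\le\tau_0$ for all $t$.

By \eqref{eq:interval}, $\delta(Q_t)\setminus\delta(Q_1)\subseteq\delta(Q_t)\setminus\delta(P_x^-)$. Therefore
\begin{equation}\label{eq:union}
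c\Big(\bigcup_t\delta(Q_t)\Big)\le c(\delta(Q_1))+(k-1)\tau_0<\lambda+(k-1)\tau_0 .
\end{equation}
The sets $Y_t:=D(Q_t,Q_{t+1})$, for $1\le t\le k-1$, are disjoint and non-empty. Their boundaries lie in $\bigcup_t\delta(Q_t)$. They are contained in $Z:=\bigcup_tD(P,Q_t)\subseteq Z_x$. Since all $Q_t$ lie on one side of $P$, the labeling $P$ is constant on $Z$. Order the $k$ labels so that its label on $Z$ comes last.

For each $y\ne x$, let $\alpha_y$ and $\beta_y$ be the two labels of the line in direction $y$, named so that $\alpha_y$ comes first in this order. One of $P_y^-,P_y^+$ is obtained from $P$ by changing labels $\beta_y$ into $\alpha_y$. Call it $P_y^*$, and let $\Gamma_y:=\delta(P)\setminus\delta(P_y^*)$. Then $c(\Gamma_y)\ge\tau_y(P)\ge\tau_0$.

Under $P$, every hyperedge of $\Gamma_y$ receives exactly the labels $\alpha_y$ and $\beta_y$, and its vertices with label $\beta_y$ lie in $Z_y$. By Claim \ref{clm:disjoint}, this has two consequences.
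\begin{itemize}
\item The sets $\Gamma_y$ are pairwise disjoint. Indeed, the vertices of a hyperedge that carry its later label identify $y$.
\item No hyperedge of $\Gamma_y$ meets $Z$. Indeed, a vertex of $Z$ carries the last label, so it would have label $\beta_y$ and lie in $Z_y$.
\end{itemize}
Hence the hyperedges of the $k-1$ sets $\Gamma_y$ belong to $\delta(Q_1)$ but meet no $Y_t$. They cost at least $(k-1)\tau_0$ in total. By \eqref{eq:union}, the $k$-partition
\[
\big(Y_1,\dots,Y_{k-1},\,V\setminus(Y_1\cup\dots\cup Y_{k-1})\big)
\]
costs less than $\lambda$. This contradiction proves Theorem \ref{thm:strict}. \qed

\section{Conclusion and Open Problems}\label{sec:open}

We have shown that $n^{k+o(1)}$ maximum flows suffice to list all minimum $k$-cut-sets deterministically. Three questions remain.
\begin{enumerate}
\item Can \enumcut{} be solved deterministically in time $O(n^{k-1}p)$? This would match the worst-case explicit output size, and we were unable to prove it. One obstacle is that each expansion task takes $O(n)$ flows. Recent randomized work finds a second minimum $(s,t)$-cut of a graph in almost-linear time \cite{FLSW}, and a hypergraph analogue may help.

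\item Can the bound in Theorem \ref{thm:strict} be improved to $O(n^{k-1})$? Our proof uses Ramsey's theorem and gives very large constants as $\gamma$ approaches $k-1$.

\item What is the exact maximum number of minimum $k$-cut-sets? For $k\ge3$, it exceeds $\binom nk$. Take a unit-cost cycle of even length $n\ge2k$, and add a hyperedge of cost $k-2$ on every second vertex. Then $\lambda=2k-2$. This value is attained by every partition into $k$ arcs, and by isolating any $k-1$ vertices outside the hyperedge. These give $\binom nk+\binom{n/2}{k-1}$ minimum $k$-cut-sets. Is the maximum $\binom nk+O(n^{k-1})$?
\end{enumerate}

\end{document}
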